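\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Otil}{\widetilde{O}}
\newcommand{\Cut}{\textsc{Cut}}
\renewcommand{\arraystretch}{1.3}

\title{Deterministic Edge Connectivity\\ using Near-Linear Cut Queries, by Averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Anand, Saranurak, and Wang proved that a global min-cut of a simple $n$-vertex graph can be found deterministically with $\Otil(n^{5/3})$ cut queries, and later work lowered the bound to $\Otil(n^{3/2})$. We give a short, self-contained proof that $O(n\log^2 n)$ queries suffice, which is optimal up to logarithmic factors. The algorithm averages probability distributions along edges and then merges vertices whose distributions are close. It uses no flows, dominating sets, forest packings, or expander decompositions.
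\end{abstract}

\section{Introduction}

The edge connectivity of a graph $G=(V,E)$ is the least number of edges whose removal disconnects it, and a cut of this size is a global min-cut. We study the problem in the \emph{cut-query} model. The algorithm is given $V$, and learns about $E$ only by choosing sets $S\subseteq V$ and receiving the number $\Cut(S)$ of edges that leave $S$.

With randomization, $\Otil(n)$ queries suffice for simple graphs, as shown by Rubinstein, Schramm, and Weinberg~\cite{RSW18}.\footnote{The notation $\Otil(\cdot)$ suppresses factors polylogarithmic in $n$.} This was later extended to weighted graphs~\cite{MN20} and sharpened to $O(n)$ for simple graphs~\cite{AEG22}. Deterministic algorithms need $\Omega(n)$ queries~\cite{HMT88}. The first deterministic bound with exponent below $2$ was the $\Otil(n^{5/3})$ of Anand, Saranurak, and Wang~\cite[Theorem~1.1]{ASW25}. Kenneth-Mordoch~\cite{Ken26} improved it to $\Otil(n^{3/2})$. Buraczewski and Gawrychowski~\cite{BG26} reached the same bound through a better max-flow algorithm, and Lee~\cite{Lee26} obtained it for weighted graphs.

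The simplest earlier proof that we know is that of~\cite{Ken26}. For small minimum degree it packs spanning forests. For large minimum degree it takes from~\cite{ASW25} a construction of small dominating sets, along with a lemma that small cuts separate them. It then computes flows between the dominating vertices, by shortcutting augmenting paths while maintaining a spanning forest of the unused edges. Both~\cite{ASW25} and~\cite{Ken26} leave the following question open.

\begin{center}
\emph{Is a near-linear number of cut queries enough\\ to compute edge connectivity deterministically?}
\end{center}

We show that it is, by an argument that needs none of these ingredients.

\begin{theorem}\label{thm:mincut}
A global min-cut of a simple undirected graph on $n\ge2$ vertices can be computed deterministically with $O(n\log^2 n)$ cut queries.
\end{theorem}

The proof rests on two short lemmas about a single loop. Its only tools are binary search and the strong concavity of entropy, and we prove both. The algorithm also runs in polynomial time.

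Anand, Saranurak, and Wang derive their theorem from a max-flow algorithm that makes $\Otil(n^{5/3}W)$ queries when capacities are integers bounded by $W$~\cite[Theorem~1.2]{ASW25}. We do not need that result, but it too follows from our two lemmas (Appendix~\ref{app:flow}).

\paragraph{Related Techniques.}
Kawarabayashi and Thorup~\cite{KT19} showed that a simple graph can be contracted to $\Otil(n)$ edges while keeping every non-trivial min-cut, and~\cite{RSW18} brought such contractions to the cut-query model. From~\cite{KT19} we take this goal, and also the observation that in such a cut every vertex has at least half of its neighbors on its own side. Their algorithm likewise diffuses mass and sets aside vertices that have lost many edges. Cuts in which every vertex keeps many neighbors on its side are called \emph{friendly} in~\cite{AKT22}, and were used for $s$-$t$ cuts there and in~\cite{KK26}.

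Averaging distributions along edges, and bounding the mass that crosses a cut, come from the cut-matching game of Khandekar, Rao, and Vazirani~\cite{KRV09}. The entropy potential comes from the analysis of that game by Khandekar, Khot, Orecchia, and Vishnoi~\cite{KKOV07}; see also~\cite{MSW22} for averaging along random edges. Binary search for an edge that improves a known potential appears in~\cite{JNS26,BG26}, with a potential that sums over cuts. Our contribution is to average greedily on $G$ itself, at a small rate and at most once per edge, and to show that the final distributions already determine a safe contraction.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|p{9.3cm}|}
\hline
 & Queries & Ingredients \\ \hline
\cite{ASW25} & $\Otil(n^{5/3})$ & dominating sets, blocking flows, isolating cuts, splitters, cut-matching game, expander pruning \\ \hline
\cite{Ken26} & $\Otil(n^{3/2})$ & dominating sets, forest packing, shortcutting of augmenting paths, spanning forest maintenance \\ \hline
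\cite{BG26} & $\Otil(n^{3/2})$ & the reduction of~\cite{ASW25} with a new max-flow algorithm \\ \hline
\cite{Lee26} & $\Otil(n^{3/2})$ & tree cut sparsifiers, tree packing, two-respecting cuts \\ \hline
\textbf{This paper} & $O(n\log^2 n)$ & averaging, one contraction \\ \hline
\end{tabular}
\caption{Deterministic cut-query algorithms for global min-cut in simple graphs. The algorithm of~\cite{Lee26} also handles weights.}
\end{table}

\section{Technical Overview}

\paragraph{Averaging:}
Every vertex $v$ holds a distribution $p_v$ on $V$, initially concentrated on $v$. While some unused edge joins two vertices whose distributions are far apart, we use that edge: its endpoints exchange a small constant fraction of their mass. Each exchange raises the total entropy by a constant, so only $O(n\log n)$ edges are used. The algorithm knows all the distributions, so it can find each such edge by binary search. At the end, every unused edge joins two close distributions.

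\paragraph{Global minimum cut:}
Fix a min-cut with $\lambda$ edges and at least two vertices on each side. Each cut edge is used at most once, so the mass that ends up on the wrong side is a small fraction of $\lambda$. Suppose that less than a quarter of the edges at $v$ are used. Then unused edges join $v$ to more than $\lambda/4$ distinct vertices on its own side. One of them holds little mass from the other side, and $p_v$ is close to its distribution. Hence $p_v$ lies mostly on the side of $v$.

Two such vertices with close distributions must therefore be on the same side, and we merge them. The other vertices have $O(n\log n)$ edges in total, and we learn them all. Every edge still unknown has then become a loop, so we can finish without further queries.

\section{Preliminaries}

\paragraph{Graphs:}
Let $G=(V,E)$ be a simple graph with $n\ge 2$ vertices and edge connectivity $\lambda$. A \emph{cut} is a partition $(S,\overline S)$ of $V$ into two nonempty sides, and $\partial S$ is the set of edges between them. The cut is \emph{non-trivial} if each side has at least two vertices. For $F\subseteq E$, let $\deg_F(v)$ count the edges of $F$ at $v$. Note that $\deg(v)=\Cut(\{v\})\ge\lambda$ for every $v$.

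\paragraph{Queries:}
Apart from asking for degrees, we access $G$ only through the following standard \emph{search}~\cite{RSW18}.

\begin{fact}\label{fact:search}
Given $u\in V$ and $B\subseteq V\setminus\{u\}$, we can find a neighbor of $u$ in $B$, or determine that there is none, with $O(\log n)$ cut queries.
\end{fact}
\begin{proof}
The number of edges from $u$ to $B$ is $\frac12\big(\Cut(\{u\})+\Cut(B)-\Cut(B\cup\{u\})\big)$. If it is positive, split $B$ in half and continue with a half for which it is positive, until one vertex remains.
\end{proof}

By leaving the neighbors already found out of $B$, we can list edges at $u$ with one search per edge.

\paragraph{Distributions:}
Two probability distributions $p,q$ on $V$ are \emph{close} if $\|p-q\|_1\le\frac12$. Since $p(X)-q(X)=q(\overline X)-p(\overline X)$, close distributions satisfy
\begin{equation}\label{eq:close}
|p(X)-q(X)|\le\tfrac14\qquad\text{for every }X\subseteq V.
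\end{equation}
The entropy $H(p)=-\sum_x p(x)\ln p(x)$ lies in $[0,\ln n]$. It is well known to be strongly concave.

\begin{fact}\label{fact:entropy}
For distributions $p,q$ on $V$ and $\eta\in[0,1]$,
\[
H\big((1-\eta)p+\eta q\big)\ \ge\ (1-\eta)H(p)+\eta H(q)+\tfrac12\eta(1-\eta)\|p-q\|_1^2 .
\]
\end{fact}
\begin{proof}
Discard the coordinates where both $p$ and $q$ vanish, and let $r_t=(1-t)p+tq$. For $0<t<1$, Cauchy--Schwarz and $\sum_x r_t(x)=1$ give
\[
-\frac{d^2}{dt^2}H(r_t)=\sum_x\frac{(p(x)-q(x))^2}{r_t(x)}\ \ge\ \|p-q\|_1^2 .
\]
So the continuous function $g(t)=H(r_t)-\frac12t(1-t)\|p-q\|_1^2$ is concave on $[0,1]$. The claim is the inequality $g(\eta)\ge(1-\eta)g(0)+\eta g(1)$.
\end{proof}

\section{Averaging Algorithm}\label{sec:averaging}

This section analyzes Algorithm~\ref{alg:average}. We call two vertices $u,v$ \emph{close} when their current distributions $p_u,p_v$ are close, whether or not they are adjacent.

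\begin{algorithm}[H]
\caption{Averaging at rate $\eta\in(0,\frac12]$}\label{alg:average}
\begin{algorithmic}[1]
\State Set $F\gets\emptyset$. For each $v\in V$, let $p_v$ be the distribution with all its mass on $v$.
\While{there is an edge $uv\in E\setminus F$ whose endpoints are not close}
\State Add $uv$ to $F$.
\State $(p_u,\,p_v)\gets\big((1-\eta)p_u+\eta p_v,\ (1-\eta)p_v+\eta p_u\big)$.
\EndWhile
\end{algorithmic}
\end{algorithm}

\subsection{Few Edges are Used}

\begin{lemma}\label{lem:cost}
Algorithm~\ref{alg:average} ends with $|F|\le 8\eta^{-1}n\ln n$, and it can be run deterministically with $O(\eta^{-1}n\log^2 n)$ cut queries.
\end{lemma}
\begin{proof}
Apply Fact~\ref{fact:entropy} to both new distributions and add the two inequalities. This shows that an iteration raises $\sum_w H(p_w)$ by at least $\eta(1-\eta)\|p_u-p_v\|_1^2\ge\eta/8$. The sum stays in $[0,n\ln n]$, which gives the bound on $|F|$.

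Call an edge \emph{eligible} if it satisfies the loop condition. We maintain a set $Q$, initially $V$, that contains an endpoint of every eligible edge. While $Q\neq\emptyset$, take any $u\in Q$ and search for a neighbor of $u$ in the known set
\[
B=\{v\in V : uv\notin F\text{ and $v$ is not close to }u\}.
\]
If there is none, remove $u$ from $Q$. If we find $v$, perform the iteration for $uv$ and insert $v$ into $Q$. Only edges at $u$ or $v$ can become eligible, and both vertices are in $Q$, so the invariant holds. Once $Q$ is empty, no edge is eligible.

There are $|F|$ successful searches. Each unsuccessful search removes a vertex from $Q$, so there are at most $n+|F|$ of those. Each search costs $O(\log n)$ queries by Fact~\ref{fact:search}.
\end{proof}

\subsection{Close Anchored Vertices Lie on the Same Side}

From now on, $F$, the distributions $p_v$, and closeness refer to the end of the algorithm. In particular, the endpoints of every edge in $E\setminus F$ are close.

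\begin{definition}
A vertex is \emph{anchored} for a cut $(S,\overline S)$ if edges of $E\setminus F$ join it to more than $16\eta\,|F\cap\partial S|$ vertices on its own side.
\end{definition}

\begin{lemma}\label{lem:anchor}
If two close vertices are both anchored for a cut $(S,\overline S)$, then they lie on the same side of it.
\end{lemma}
\begin{proof}
Let the \emph{leak} $\ell(v)$ be the mass that $p_v$ puts on the side not containing $v$. We follow the total leak $L=\sum_v\ell(v)$ through the algorithm. Initially $L=0$. An iteration on an edge within one side leaves $L$ unchanged. An iteration on an edge $uv\in\partial S$ changes $\ell(u)$ to $(1-\eta)\ell(u)+\eta(1-\ell(v))\le\ell(u)+\eta$, and likewise for $v$. No edge is used twice, so at the end
\[
L\le 2\eta\,|F\cap\partial S| .
\]

An anchored vertex $v$ is thus close to more than $8L$ vertices on its own side. Their leaks sum to at most $L$, so one of them has leak less than $\frac18$. By~\eqref{eq:close}, $\ell(v)<\frac18+\frac14=\frac38$.

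Hence, if $u\in S$ and $v\in\overline S$ are both anchored, then $p_u(S)>\frac58$ and $p_v(S)<\frac38$. By~\eqref{eq:close}, they are not close.
\end{proof}

\section{Global Min-cut Algorithm}\label{sec:mincut}

\begin{proof}[Proof of Theorem~\ref{thm:mincut}]
The algorithm averages once and contracts once.

\paragraph{Algorithm:}
\begin{enumerate}
\item Query all degrees, and run Algorithm~\ref{alg:average} with $\eta=\frac1{64}$.
\item Call $v$ \emph{light} if $\deg_F(v)<\frac14\deg(v)$, and \emph{heavy} otherwise. List all edges at heavy vertices.
\item Merge every two light vertices that are close, taking the transitive closure. Delete loops and keep parallel edges. Call the resulting multigraph $G'$.
\item Return the smaller of two cuts: the cut around a vertex of minimum degree in $G$, and a min-cut of $G'$ (if $G'$ has at least two vertices).
\end{enumerate}

\paragraph{Correctness:}
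Every cut of $G'$ is a cut of $G$ of the same size. If some min-cut of $G$ has a single vertex on one side, then the first candidate in Step~4 is optimal. So it suffices to show that every non-trivial min-cut $(S,\overline S)$ of $G$ survives in $G'$.

Every vertex has at least half of its edges going to its own side, since otherwise moving it across would give a smaller cut (both sides stay nonempty). As $G$ is simple, these edges lead to distinct vertices. So edges of $E\setminus F$ join a light vertex $v$ to more than
\[
\tfrac12\deg(v)-\tfrac14\deg(v)\ \ge\ \tfrac14\lambda\ \ge\ 16\eta\,|F\cap\partial S|
\]
vertices on its own side. That is, every light vertex is anchored. By Lemma~\ref{lem:anchor}, Step~3 merges only vertices on the same side, and the cut survives.

\paragraph{Query complexity:}
By Lemma~\ref{lem:cost}, Step~1 takes $O(n\log^2n)$ queries and $|F|=O(n\log n)$. The degrees of the heavy vertices sum to at most $4\sum_v\deg_F(v)=8|F|$, so Step~2 also takes $O(n\log^2 n)$ queries.

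An edge that is still unknown after Step~2 lies outside $F$, so its endpoints are close. They are also both light, so they are merged. We therefore know every edge of $G'$, and Steps~3 and~4 need no queries.
\end{proof}

All probabilities that arise are integer multiples of $64^{-|F|}$, so they have $O(n\log n)$ bits. With any polynomial-time min-cut algorithm in Step~4, the whole algorithm runs in polynomial time.

\section{Conclusion}

The deterministic cut-query complexity of edge connectivity in simple graphs lies between $\Omega(n)$ and $O(n\log^2 n)$. One logarithm in the upper bound is the range of the entropy, and the other is the cost of binary search. We do not know whether both can be removed, which would match the randomized bound of~\cite{AEG22}.

Our proof needs the edges at a vertex to reach many distinct neighbors, so it does not extend to arbitrary weights. There, the best deterministic bound we know remains the $\Otil(n^{3/2})$ of~\cite{Lee26}.

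\appendix

\section{Flow Algorithm}\label{app:flow}

This appendix is not needed for Theorem~\ref{thm:mincut}. Here the edges of $G$ have capacities in $\{1,\dots,W\}$, and $\Cut(S)$ is the total capacity of $\partial S$. The search of Fact~\ref{fact:search} works as before, and it also reveals the capacity of the edge it finds. Algorithm~\ref{alg:average} ignores capacities, so Lemmas~\ref{lem:cost} and~\ref{lem:anchor} hold unchanged.

\begin{theorem}\label{thm:flow}
Given distinct $s,t\in V$, an explicit maximum $s$-$t$ flow can be computed deterministically with $O((nW)^{3/2}\log^2 n)$ cut queries.
\end{theorem}

This implies the $\Otil(n^{5/3}W)$ bound of~\cite[Theorem~1.2]{ASW25}. If $W\le n^{1/3}$, then $(nW)^{3/2}\le n^{5/3}W$. Otherwise $n^2\le n^{5/3}W$, and we can afford to learn every capacity. For $W=1$, the $O(n^{3/2}\log n)$ bound of~\cite{BG26} is better than ours by a logarithmic factor; that paper also treats bounded capacities.

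\begin{proof}
We learn a subgraph that contains a maximum flow.

\paragraph{Algorithm:}
Let $k=\lceil\sqrt{nW}\,\rceil$, and run Algorithm~\ref{alg:average} with $\eta=1/(16k)$. List all edges at $s$ and $t$. At every other vertex $v$, list $2W(k+\deg_F(v))+1$ edges, or all of its edges if it has fewer. Let $K$ be the graph on $V$ formed by $F$ and the listed edges. Return a maximum $s$-$t$ flow of $K$.

\paragraph{Correctness:}
Let $(S,\overline S)$ be a minimum $s$-$t$ cut of $K$. Its capacity in $K$ is at most that of the cut around $s$, which is at most $nW\le k^2$. Since $K$ contains $F$, we get $16\eta\,|F\cap\partial S|\le k$.

Let $uv$ be an edge of $G$ missing from $K$. Then $v\notin\{s,t\}$, and the edges of $K$ at $v$ have total capacity more than $2W(k+\deg_F(v))$. At least half of this capacity goes to the side of $v$, since otherwise moving $v$ across would give a smaller $s$-$t$ cut of $K$. So $v$ has more than $k+\deg_F(v)$ neighbors on its own side, and more than $k$ of them are joined to it by edges outside $F$. Thus $v$ is anchored, and by symmetry so is $u$. They are close because $uv\notin F$, so Lemma~\ref{lem:anchor} puts them on the same side.

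The cut $(S,\overline S)$ therefore has the same capacity in $G$ as in $K$. By the max-flow min-cut theorem in $K$, the returned flow has this value, so it is maximum in $G$.

\paragraph{Query complexity:}
By Lemma~\ref{lem:cost}, averaging takes $O(kn\log^2n)$ queries and $|F|=O(kn\log n)$. The listing takes $O(Wkn+W|F|)$ searches. The total is $O(Wkn\log^2 n)=O((nW)^{3/2}\log^2 n)$ queries.
\end{proof}

\end{document}
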